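\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\renewcommand{\qedsymbol}{$\blacksquare$}

\title{Hitting measure rigidity on closed surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a diffusion on a closed surface of genus at least two is determined, up to isotopy and time change, by the class of its hitting measure at infinity. Neither reversibility nor a curvature condition is assumed. This comes from a theorem \textit{\`a la Otal} for elliptic operators: the exponential rates of the Green function along the elements of the fundamental group determine the operator, up to the obvious transformations. In particular, these rates at a single non zero energy determine an arbitrary Riemannian metric. We also show that the hitting measure of a finitely supported random walk on the surface group is singular to that of every diffusion.
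\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed connected oriented surface of genus at least $2$, with universal cover $\widetilde S$ and fundamental group $\Gamma$. The Gromov boundary $\partial\Gamma$ is a circle, which compactifies $\widetilde S$ independently of any metric.

By a \textbf{diffusion} on $S$ we mean the process generated by $L=\Delta_g+Y$, where $g$ is any smooth Riemannian metric and $Y$ any smooth vector field. Its lift to $\widetilde S$ converges almost surely to a point of $\partial\Gamma$. The law of this point is the \textbf{hitting measure}, and its class does not depend on the starting point.

How much of a process can be read on this measure class? Boulanger and Glorieux \cite{BG} raised the question for their Dirichlet random walk, asking whether two hyperbolic metrics on $S$ give singular hitting measures. For a diffusion, two operations clearly go unnoticed at infinity. One may move the process by an isotopy, and one may change its clock, that is multiply $L$ by a positive function. Our first theorem says that nothing else is lost.

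\begin{theorem}\label{th-diffusion}
Let $L_1,L_2$ generate two diffusions on $S$. Their hitting measures are singular to one another, unless
$$\phi^*L_2=\alpha L_1$$
for a diffeomorphism $\phi$ of $S$ isotopic to the identity and a smooth function $\alpha>0$.
\end{theorem}

For instance, on a hyperbolic surface two different drifts $Y$ always give singular hitting measures, and only $Y=0$ gives the Lebesgue class.

We deduce this from a statement about all real elliptic operators $L=\Delta_g+Y-V$ with smooth coefficients. Following Ancona, call $L$ \textbf{weakly coercive} if $Lf\le-\e f$ for some $\e>0$ and some positive function $f$ on $\widetilde S$. It then has a minimal Green function $G$ on $\widetilde S$. Its \textbf{marked Green spectrum} is the function
$$\ell_L(\gamma):=-\lim_{n\to\infty}\frac1n\log G(x,\gamma^nx),\qquad\gamma\in\Gamma\setminus\{1\},$$
which does not depend on $x$. Here is our main result.

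\begin{theorem}[rigidity]\label{th-main}
Two weakly coercive operators $L_1,L_2$ on $S$ have the same marked Green spectrum if and only if
$$(\phi^*L_2)u=\alpha\,\beta^{-1}L_1(\beta u)\qquad\text{for all }u\in C^\infty(S),$$
for a diffeomorphism $\phi$ isotopic to the identity and smooth functions $\alpha,\beta>0$ on $S$.
\end{theorem}

\begin{corollary}\label{cor-energy}
Let $g_1,g_2$ be any two smooth metrics on $S$. Let $\lambda\neq0$ be smaller than the bottom of the spectrum of both universal covers; any $\lambda<0$ will do. If $\Delta_{g_1}+\lambda$ and $\Delta_{g_2}+\lambda$ have the same marked Green spectrum, then there is an isometry from $g_1$ to $g_2$ isotopic to the identity.
\end{corollary}

One step of the proof also separates diffusions from random walks on the group.

\begin{theorem}\label{th-walk}
Let $\mu$ be a probability measure on $\Gamma$ whose support is finite and generates $\Gamma$ as a semigroup. Its hitting measure is singular to the hitting measure of every diffusion on $S$.
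\end{theorem}

For two Brownian motions Theorem \ref{th-diffusion} is classical. By conformal invariance it reduces to the fact that the boundary map between two cocompact Fuchsian representations is either M\"obius or singular. The comparisons of the harmonic, Liouville and Bowen--Margulis measures by Katok \cite{Kat} and Ledrappier \cite{Led90} rest on the same invariance, which gives nothing once there is a drift or a potential. Harmonic measures in the presence of a drift were studied by Hamenst\"adt \cite{Ham}. That the measure class and the Green function carry the same information is well known, see \cite{Led95,BHM}. What is new here is the passage from there to the operator.

Corollary \ref{cor-energy} is a counterpart of marked length spectrum rigidity, proved by Otal \cite{Ota} and Croke \cite{Cro} in negative curvature and by Guillarmou, Lefeuvre and Paternain \cite{GLP} for Anosov surfaces. For lengths some hypothesis on the metric is necessary, since minimising curves can miss an open set. For the Green spectrum none is. When the diffusion is the hyperbolic Brownian motion, Theorem \ref{th-walk} is the singularity conjecture for surface groups, recently proved by B\'enard \cite{Ben} and by Kosenko and Tiozzo \cite{KT}. Our proof follows the scheme of \cite{KT}.

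Theorem \ref{th-main} is also a Calder\'on problem with data at infinity. For the planar Calder\'on problem we refer to \cite{Nac,APL,Buk}. A reversible diffusion lifts to a bounded measurable conductivity on the disc, so that case of Theorem \ref{th-diffusion} should also be accessible through \cite{APL}. In general the lifted drift and potential blow up like $(1-|z|)^{-1}$ and $(1-|z|)^{-2}$ while oscillating at every scale, and these results do not apply.

We do not settle the question of \cite{BG} for the Dirichlet random walk itself, because it has jumps. Theorem \ref{th-diffusion} cannot hold for jump processes in general: jumping uniformly in a hyperbolic ball gives the Lebesgue class for every radius, and so do the discretisations of Brownian motion in \cite{LS}. Our proof also uses the topology of the plane in an essential way, and we do not know what happens in higher dimension.

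\section{Overview of the article.}\label{sec-overview}

We collect here the potential theory that we need, state the two analytic results behind Theorem \ref{th-main}, and explain how they are used.

Let $L$ be weakly coercive. After multiplying $L$ by a positive function we may assume that $g$ is hyperbolic. We identify $\widetilde S$ with the unit disc $\D$ and $\partial\Gamma$ with the unit circle. We write $d$ for the hyperbolic distance and $\dist$ for the Euclidean one. We set $D(\zeta,r):=\{z\in\D:|z-\zeta|<r\}$, and $\omega(z,I)$ is the classical harmonic measure of an arc $I$ seen from $z$. Unless stated otherwise, the positive constants $c,C$ depend only on the operators. A \emph{solution} is a real solution of $Lu=0$.

The adjoint $L^*$ for the hyperbolic area is again weakly coercive, with Green function $G(y,x)$. Everything below applies to it, and the corresponding objects carry a star. Fix smooth positive functions $h,h^*$ on $\D$ with
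$$h=G(\cdot,0),\qquad h^*=G(0,\cdot)\qquad\text{on }\{|z|\ge1/4\}.$$
Let $\bar G(x,y):=G(x,y)$ if $d(x,y)\ge1$, and $\bar G(x,y):=1$ otherwise.

\begin{theorem}[Ancona \cite{Anc87,Anc90}, see also \cite{KL}]\label{th-ancona}\
\begin{enumerate}
\item[(i)] Positive solutions satisfy uniform Harnack inequalities on hyperbolic balls, and $G(x,y)\asymp1$ when $d(x,y)=1$.
\item[(ii)] If $y$ is at bounded distance from the geodesic $[x,z]$, then $\bar G(x,z)\asymp\bar G(x,y)\bar G(y,z)$. Moreover $\bar G(x,y)\bar G(y,x)\le Ce^{-cd(x,y)}$.
\item[(iii)] Let $|\eta|=1$ and $r\le1/2$. If $u\ge0$ is a solution on $D(\eta,r)$ and $u/h$ is bounded, then $\sup u/h\le C\inf u/h$ on $D(\eta,r/2)$.
\item[(iv)] Let $v$ be a subsolution on an open set $\Omega\subset\D$, with $v/h$ bounded above and $\limsup v\le0$ at every point of $\partial\Omega\cap\D$. Then $v\le0$.
\item[(v)] The Martin boundary is the circle, and all its points are minimal. In particular $K_\xi:=\lim_{z\to\xi}G(\cdot,z)/G(0,z)$ exists, and a finite signed measure $\sigma$ with $\int K_\xi\,d\sigma(\xi)=0$ is zero.
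\end{enumerate}
\end{theorem}

The last inequality in (ii) is usually stated as $G\le Ce^{-cd}G_t$ for $d\geq 1$, where $G_t$ is the Green function of $L+t$ for a small $t>0$. Our form follows, since $G_t(x,y)\le Cf(x)/f(y)$ for $d(x,y)\ge1$ and any positive $f$ with $(L+t)f=0$.

\begin{lemma}\label{lem-holder}
Let $\zeta\in\overline\D$ and $D(\zeta,r)\subset\{|z|>1/2\}$. Let $u$ be a solution on $D(\zeta,r)$ such that $w=u/h$ is bounded. Then $w$ extends continuously to the points of the circle at distance less than $r$ from $\zeta$, and
$$|w(z)-w(\zeta)|\le C\,(|z-\zeta|/r)^c\,\sup|w|.$$
\end{lemma}

\begin{proof}
If $|\zeta|=1$, apply (iii) to $(\sup w)h-u$ and to $u-(\inf w)h$. The oscillation of $w$ drops by a fixed factor each time the radius is halved. If $t=1-|\zeta|<r/10$, this case, used at $\zeta/|\zeta|$, gives the claim for $|z-\zeta|\ge t/2$. The interior gradient estimate for $w-w(\zeta)$ then gives it for $|z-\zeta|<t/2$. If $t\ge r/10$ the interior estimate suffices.
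\end{proof}

\begin{definition}
A solution $u$ defined near an open arc \textbf{has a trace} on this arc if $u/h$ is bounded near each of its points. The trace $\tr u$ is the boundary value of $u/h$.
\end{definition}

The trace plays the role of the normal derivative of a function vanishing on the boundary. If $x$ and $z$ stay near two disjoint closed arcs, then $G(x,z)\asymp h(x)h^*(z)$ by (ii). By Lemma \ref{lem-holder}, the quotient is uniformly H\"older in each variable. So the \textbf{Na\"im kernel}
$$\Theta(\eta,\xi):=\lim_{x\to\eta,\ z\to\xi}\frac{G(x,z)}{h(x)h^*(z)}=\tr K_\xi(\eta)=\tr K^*_\eta(\xi)$$
exists, and is positive and continuous for $\eta\ne\xi$. We will often use the rough bound
\begin{equation}\label{eq-rough}
K_\xi(z)\le C\,|z-\xi|^{-C}\,h(z).
\end{equation}
To see it, let $p\in[0,\xi)$ satisfy $1-|p|=|z-\xi|/2$. This point is at bounded distance from $[z,\xi)$ and from $[z,0]$. By (ii) and (i), $K_\xi(z)/h(z)\asymp K_\xi(p)/h(p)\le Ce^{Cd(0,p)}$.

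It follows that $u=\int K_\xi\,d\sigma(\xi)$ has a trace off the support of $\sigma$, namely $\tr u=\int\Theta(\cdot,\xi)\,d\sigma(\xi)$.

The technical core of the article is that a solution can be recovered from its trace, although the equation has no regularity at the circle.

\begin{proposition}[unique continuation at infinity]\label{prop-uc}
Let $u$ be a solution on a connected open set containing some $D(\eta,r)$ with $|\eta|=1$. If $u$ has trace zero on an arc around $\eta$, then $u=0$.
\end{proposition}

We need a quantitative version with the sharp exponent.

\begin{proposition}[two constants estimate]\label{prop-two}
Let $0<\rho\le1/4$. Let $I$ and $J'\subset J$ be closed arcs with $\dist(I,J)\ge\rho$ and $\dist(J',\partial\D\setminus J)\ge\rho$. Let $u=\int_IK_\xi\,d\sigma(\xi)$, where $|\sigma|(I)\le1$, and let $s>0$ satisfy $\|\tr u\|_{L^2(J)}\le s$. Then
$$\frac{|u(z)|}{h(z)}\le C\left(\frac{\log(2+1/s)}\rho\right)^Cs^{\,\omega(z,J')}\qquad\text{whenever }\omega(z,J')\ge1/4.$$
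\end{proposition}

Section \ref{sec-rigidity} derives Theorem \ref{th-main} from these two propositions. Equal spectra give essentially equal Na\"im kernels. From the singular value decomposition of this common kernel we build a \emph{mixed Green function}, which solves the adjoint of the first equation and whose trace is a Martin kernel of the second. It is singular at exactly one point, where it has a pole of finite order. This identifies the two conformal structures, and produces a differential operator sending solutions of $L_1$ to solutions of $L_2$. Since the Euler characteristic is negative, this operator has order zero.

Continuing a Green function from boundary data is a known strategy in inverse problems \cite{LTU}, and mixed Green kernels appear in recent work on the anisotropic Calder\'on problem, see \cite{Rev}. Our series is modelled on the doubly orthogonal expansions used for separately analytic functions \cite{Zah}.

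Section \ref{sec-two} deduces Proposition \ref{prop-two} from Proposition \ref{prop-uc}. The latter is proved in Section \ref{sec-uc}, which relies only on the present section. Section \ref{sec-hitting} contains the proofs of Theorem \ref{th-diffusion} and Corollary \ref{cor-energy}, and the appendix that of Theorem \ref{th-walk}.

\section{Rigidity theorem}\label{sec-rigidity}

One direction of Theorem \ref{th-main} is immediate. The functions $\alpha,\beta$ change $G$ by a bounded factor, and $\phi$ has a lift which commutes with $\Gamma$.

In the rest of this section we prove the other direction, taking Propositions \ref{prop-uc} and \ref{prop-two} for granted. So assume that $\ell_{L_1}=\ell_{L_2}$. Each $L_i$ is normalised as in Section \ref{sec-overview} and has its own disc $\D_i$. Both unit circles are identified with $\partial\Gamma$, and the resulting homeomorphism between them is H\"older in both directions.

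\subsection{From the spectrum to the Na\"im kernel.}\label{subsec-naim}

For one operator, set $c(\gamma,\xi):=K_\xi(\gamma^{-1}0)$ and $c^*(\gamma,\eta):=K^*_\eta(\gamma^{-1}0)$. The invariance of $G$ gives
\begin{equation}\label{eq-equiv}
K_\xi\circ\gamma^{-1}=c(\gamma,\xi)\,K_{\gamma\xi},\qquad
\Theta(\gamma\eta,\gamma\xi)=\frac{\Theta(\eta,\xi)}{c^*(\gamma,\eta)\,c(\gamma,\xi)}.
\end{equation}
So $c$ and $c^*$ are multiplicative cocycles. They are H\"older, with a fixed exponent, by Lemma \ref{lem-holder}. At the attracting point $\gamma^+$ of $\gamma$ we have $c(\gamma,\gamma^+)=\lim_n G(0,\gamma^{n+1}0)/G(0,\gamma^n0)$. Thus the limit defining $\ell_L$ exists, and
\begin{equation}\label{eq-periods}
c(\gamma,\gamma^+)=e^{-\ell_L(\gamma)},\qquad c^*(\gamma,\gamma^+)=e^{-\ell_L(\gamma^{-1})}.
\end{equation}

\begin{lemma}\label{lem-naim}
There are positive continuous functions $a,b$ on $\partial\Gamma$ such that
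$$\Theta_1(\eta,\xi)=b(\eta)\,\Theta_2(\eta,\xi)\,a(\xi),$$
and such that $\widehat K_\xi:=a(\xi)K^2_\xi$ satisfies $\widehat K_\xi\circ\gamma^{-1}=c_1(\gamma,\xi)\widehat K_{\gamma\xi}$.
\end{lemma}

\begin{proof}
We use Liv\v sic's theorem in the form given in \cite{Led95}: two H\"older cocycles on $\partial\Gamma$ which agree at every pair $(\gamma,\gamma^+)$ differ by a H\"older coboundary. By \eqref{eq-periods} we get $a,b$ with
$$c_2(\gamma,\xi)=c_1(\gamma,\xi)\frac{a(\gamma\xi)}{a(\xi)},\qquad c_2^*(\gamma,\eta)=c_1^*(\gamma,\eta)\frac{b(\gamma\eta)}{b(\eta)}.$$
The second claim follows from \eqref{eq-equiv}. So does the $\Gamma$-invariance of the continuous function $b\,\Theta_2\,a/\Theta_1$. Since $\Gamma$ has a dense orbit on pairs of distinct points, this function is constant. We absorb the constant in $b$.
\end{proof}

\subsection{The mixed Green function.}

We say that closed arcs $I'\subset I$, $J'\subset J$ of $\partial\Gamma$ are \textbf{$\rho$-separated}, where $\rho\le 1/4$, if in both discs
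$$\dist(I,J),\quad\dist(I',\partial\Gamma\setminus I),\quad\dist(J',\partial\Gamma\setminus J)\quad\text{are at least }\rho.$$
Let $m$ be the sum of the two arc length measures on $\partial\Gamma$. Consider the compact operator
$$\mathcal K:L^2(I,m)\to L^2(J,m),\qquad\mathcal Kf(\eta)=\int_I\Theta_1(\eta,\xi)f(\xi)\,dm(\xi),$$
and let $s_1\ge s_2\ge\dots$ be its non zero singular values.

\begin{lemma}\label{lem-singular}
We have $s_n\le C\rho^{-C}\exp\left(-c(\rho^2n)^{1/3}\right)$.
\end{lemma}

\begin{proof}
We work in $\D_1$. For $\|f\|\le1$ let $w=h_1^{-1}\int_IK^1_\xi f(\xi)\,dm$, so that $w=\mathcal Kf$ on $J$. Fix $k\ge1$. For $0\le j\le k$ let $U_j\subset\overline\D$ be the closed neighbourhood of $J$ of radius $\frac\rho2(1-\frac jk)$. By \eqref{eq-rough}, $|w|\le C\rho^{-C}$ on $U_0$.

By Lemma \ref{lem-holder} with $r=\rho/2k$, if $w$ vanishes on a $c\rho/k$-dense subset of $U_{j+1}$, then $\sup_{U_{j+1}}|w|\le\frac12\sup_{U_j}|w|$. Such a subset can be chosen with at most $Ck^2\rho^{-2}$ points. Hence $\mathcal K$ has norm at most $C\rho^{-C}2^{-k}$ on a subspace of codimension at most $Ck^3\rho^{-2}$. We conclude by the min-max principle.
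\end{proof}

\begin{lemma}\label{lem-series}
Let the arcs be $\rho$-separated, and let $y\in\D_2$ satisfy $\frac14\le\omega_2(y,J')\le\frac12$. For $x\in\D_1$ set
$$\e(x):=\omega_1(x,I')+\omega_2(y,J')-1.$$
On the lens $\{\e>0\}$ there is a solution of $L_1^*F=0$ whose trace on the interior of $I'$ is $\xi\mapsto\widehat K_\xi(y)$. It satisfies
$$|F(x)|\le C\,(\rho\,\e(x))^{-C}\,h_1^*(x)\,h_2(y).$$
\end{lemma}

\begin{proof}
Choose orthonormal families with $\mathcal Kf_n=s_ng_n$ and $\mathcal K^*g_n=s_nf_n$. For $f\in L^2(I,m)$ set
$$u_f:=\int_I\widehat K_\xi\,f(\xi)\,dm(\xi),\qquad v_n:=\int_JK_\eta^{1*}\,g_n(\eta)\,dm(\eta).$$
By Lemma \ref{lem-naim}, $u_f$ is a solution for $L_2$ with trace $b^{-1}\mathcal Kf$ on $J$. The function $v_n$ is a solution for $L_1^*$ with trace $s_nf_n$ on $I$. We define
$$F(x):=\sum_n\frac{u_{f_n}(y)\,v_n(x)}{s_n}.$$
Apply Proposition \ref{prop-two} to $L_2$ and $u_{f_n}$. Apply it also to $L_1^*$ and $v_n$, with the roles of $I$ and $J$ exchanged; note that $\omega_1(x,I')>1/2$ on the lens. The $n$-th term, divided by $h_1^*(x)h_2(y)$, is then at most
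$$C\rho^{-C}\log^C(2+1/s_n)\,s_n^{\e(x)}\le C(\rho\,\e(x))^{-C}s_n^{\e(x)/2}.$$
By Lemma \ref{lem-singular}, $\sum_ns_n^{\e/2}\le C\rho^{-C}\e^{-3}$. This gives the bound on $F$.

It also shows that the series for $F/h_1^*$ converges uniformly on each set $\{\e\ge\e_0\}$ with $\e_0>0$. So $L_1^*F=0$, and $F$ has a trace on the interior of $I'$, equal to the locally uniform sum $\sum_nu_{f_n}(y)f_n$. In $L^2(I,m)$ this sum is the projection of $\xi\mapsto\widehat K_\xi(y)$ on $(\ker\mathcal K)^\perp$. But if $\mathcal Kf=0$, then $u_f=0$ by Proposition \ref{prop-uc}, and in particular $u_f(y)=0$. So $\xi\mapsto\widehat K_\xi(y)$ is equal to its projection.
\end{proof}

\subsection{Recovering the conformal structure.}

Fix $y\in\D_2$. A geodesic through $y$ cuts $\partial\Gamma$ into two open arcs $I_0$ and $J_0$, each of harmonic measure $1/2$ from $y$. Let
$$H(I_0):=\{x\in\D_1:\omega_1(x,I_0)>1/2\}$$
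be the open hyperbolic half-plane of $\D_1$ with ideal boundary $I_0$.

Let $I'$ increase to $I_0$ and $J'$ increase to $J_0$. The lenses of Lemma \ref{lem-series} increase to $H(I_0)$, and the functions $F$ extend one another by Proposition \ref{prop-uc}. We get a solution of $L_1^*F=0$ on $H(I_0)$, with trace $\widehat K_\xi(y)$ on $I_0$.

Now vary the geodesic through $y$. Two distinct ones have linked endpoints. So two corresponding half-planes of $\D_1$ meet along a convex sector, whose ideal boundary is a non trivial arc. The two solutions agree on this sector, again by Proposition \ref{prop-uc}. The two half-planes coming from one geodesic are disjoint. All these solutions thus glue to a single function $F_y$, with
$$L_1^*F_y=0\ \text{ on }\D_1\setminus Z_y,\qquad\tr F_y(\xi)=\widehat K_\xi(y)\ \text{ for all }\xi\in\partial\Gamma.$$
Here $Z_y$ is the intersection of the geodesics of $\D_1$ whose endpoints are those of a geodesic through $y$. It has at most one point. If it were empty, $F_y/h_1^*$ would be bounded on $\D_1$, and Theorem \ref{th-ancona}(iv) would give $F_y=0$. This is absurd, since the trace is positive. So, as in Otal's proof \cite{Ota}, concurrent geodesics correspond to concurrent geodesics.

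\begin{lemma}
The identification $\psi:\partial\D_2\to\partial\D_1$ is a M\"obius map.
\end{lemma}

\begin{proof}
We have just seen that $\psi$ conjugates the half-turn about $y$ to the half-turn about the point of $Z_y$. Half-turns generate $\mathrm{PSL}_2(\R)$, so $\psi$ conjugates this group into itself. Choose upper half-plane coordinates in which $\psi$ fixes $0$, $1$ and $\infty$. The non trivial translations are the elements whose only fixed point on the circle is $\infty$, so they are conjugated to translations. Hence $\psi(s+t)=\psi(s)+\psi(t)$, and $\psi$ is the identity.
\end{proof}

The M\"obius extension of $\psi$ commutes with the two actions of $\Gamma$. It descends to a diffeomorphism of $S$ which is homotopic, hence isotopic, to the identity. We transport $L_2$ by it. From now on the two operators live on the same disc, with the same Fuchsian group and the same principal part, and $Z_y=\{y\}$. Their two origins may differ, which only affects constants.

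Let $x$ be at a small distance $t$ from $y$. Choose the geodesic through $y$ orthogonal to $[y,x]$, with $I_0$ on the side of $x$. Then $\omega(x,I_0)+\omega(y,J_0)\ge1+ct$. So Lemma \ref{lem-series} applies with $\rho\ge c_yt$ and $\e(x)\ge ct/2$. We obtain, for $x$ near $y$,
\begin{equation}\label{eq-pole}
|F_y(x)|\le C_y\,d(x,y)^{-C},
\end{equation}
with an exponent independent of $y$.

\subsection{Recovering the coefficients.}

For a distribution $T$ supported at $y$, let $G_1^*T$ be its potential, given by $x\mapsto\langle T,G_1(\cdot,x)\rangle$ for $x\ne y$. It satisfies $L_1^*G_1^*T=-T$. By elliptic regularity the limit defining $K^1_\xi$ holds in $C^\infty$ near $y$. So $G_1^*T$ has trace $\xi\mapsto\langle T,K^1_\xi\rangle$.

We write $\partial=\partial/\partial z$. We call \textbf{pure} an expression of the form $\re\sum_{j=0}^Nq_j\partial^ju$, with $q_0$ real.

\begin{lemma}\label{lem-free}
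If a pure expression vanishes at a point $y$ for $u=K^1_\xi$ and for every $\xi$, then all its coefficients vanish at $y$.
\end{lemma}

\begin{proof}
The expression defines a distribution $T$ supported at $y$, and $G_1^*T$ has trace zero. By Proposition \ref{prop-uc}, $G_1^*T$ is supported at $y$. Since $T=-L_1^*G_1^*T$, the top order symbol of $T$ is divisible by $\zeta\bar\zeta$. No non zero polynomial $\re(q\zeta^k)$ has this property, so $T=0$.
\end{proof}

\begin{proof}[Proof of (Propositions \ref{prop-uc} and \ref{prop-two} $\Rightarrow$ Theorem \ref{th-main})]
By \eqref{eq-pole}, $F_y$ extends across $y$ as a distribution. Then $T_y:=-L_1^*F_y$ is supported at $y$, and its order is at most some $N$ independent of $y$. The difference $F_y-G_1^*T_y$ solves the adjoint equation on the whole disc, and is bounded by a multiple of $h_1^*$. So it vanishes. Taking traces gives
$$\widehat K_\xi(y)=\langle T_y,K^1_\xi\rangle\qquad\text{for all }\xi.$$

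Write $L_i=(1-|z|^2)^2(\partial\bar\partial+B_i\partial+\bar B_i\bar\partial+C_i)$. If $L_1u=0$, any derivative $\partial^j\bar\partial^ku$ with $j,k\ge1$ is, by induction, a combination of the $\partial^lu$ and $\bar\partial^lu$ with $l<j+k$. So there is a pure expression $P$ such that
$$\widehat K_\xi=PK^1_\xi=\re\sum_{j=0}^Nq_j\,\partial^jK^1_\xi\qquad\text{for all }\xi.$$
By Lemma \ref{lem-free} the coefficients $q_j(y)$ are unique. Near any point they solve an invertible linear system, given by $2N+1$ suitable values of $\xi$, so they are smooth. By Lemma \ref{lem-naim}, $K^1_\xi$ and $\widehat K_\xi$ transform under $\Gamma$ with the same cocycle. Holomorphic changes of variable preserve pure expressions. By uniqueness, $P$ is therefore $\Gamma$-invariant.

Let $k$ be the largest index with $q_k\not\equiv0$, and suppose that $k\ge1$. If $L_1u=0$, then $\partial^{k+1}\bar\partial u=-B_1\partial^{k+1}u$ up to terms $\partial^lu$, $\bar\partial^lu$ with $l\le k$. Expanding $L_2Pu$, we find
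$$(1-|z|^2)^{-2}L_2Pu=\re\Big(\big(\bar\partial q_k+(B_2-B_1)q_k\big)\,\partial^{k+1}u\Big)+\big(\text{a pure expression of order}\le k\big).$$
The left side vanishes for $u=K^1_\xi$. Lemma \ref{lem-free} yields
$$\bar\partial q_k+(B_2-B_1)\,q_k=0.$$
Now $(B_2-B_1)\,d\bar z$ descends to $S$: up to a constant, it is the $(0,1)$ part of the form dual to $Y_2-Y_1$. Moreover $q_k$ descends to a section of $(T^{1,0}S)^{\otimes k}$. The last equation says that this section is holomorphic for the structure $\bar\partial+(B_2-B_1)\,d\bar z$. The bundle has degree $k\,\chi(S)<0$, so $q_k\equiv0$, a contradiction.

Thus $\widehat K_\xi=q_0K^1_\xi$, where $q_0$ is a smooth positive function on $S$. The real operator $u\mapsto q_0^{-1}L_2(q_0u)-L_1u$ has order at most one, so it is pure, and it kills every $K^1_\xi$. By Lemma \ref{lem-free} it is zero. This is the theorem, with $\beta=1/q_0$; the factor $\alpha$ comes from the normalisations.
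\end{proof}

\section{The two constants estimate}\label{sec-two}

In this section we derive Proposition \ref{prop-two} from Proposition \ref{prop-uc}. We need two lemmas. The first one carries smallness from a thin layer along the circle to the interior. The second one carries it from the trace to the layer.

\subsection{A maximum principle with harmonic weights.}

\begin{lemma}\label{lem-weight}
There is $A>0$ with the following property. Let $u$ be a solution on $\D$, $w=u/h$ and $0<\delta\le1/100$. Let $\varphi$ be a harmonic function on $\D$ which is $\delta^{-1}$-Lipschitz for the Euclidean metric. If $|w|\le Me^\varphi$ on $\{\delta/2\le1-|z|\le3\delta\}$, then
$$|w(z)|\le CM\left(\frac{1-|z|}\delta\right)^Ae^{\varphi(z)}\qquad\text{whenever }1-|z|\ge\delta.$$
\end{lemma}

\begin{proof}
By the Harnack inequality, the lower order coefficients of $h^{-1}Lh$ are bounded for the hyperbolic metric. As $w$ is real, the vector $U:=(w,(1-|z|^2)\partial w)$ then satisfies $|\bar\partial U|\le C|U|/(1-|z|)$. Set
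$$Q:=|U|\,e^{-\varphi}\,(1-|z|^2)^{-A}.$$
Let $x$ be a point where $Q$ reaches its maximum over $\{1-|z|\ge\delta\}$. We may assume that $Q(x)>0$. We claim that $1-|x|\le2\delta$, provided $A$ is large.

Suppose not. We have
$$\frac1{1-|z|^2}=\frac{1-|x|^2}{|1-\bar xz|^2}\left(1+\frac{|z-x|^2}{(1-|z|^2)(1-|x|^2)}\right).$$
Both $e^{-\varphi}$ and the first factor are moduli of holomorphic functions of $z$ without zeros. Hence
$$Q=|\widetilde U|\left(1+\frac{|z-x|^2}{(1-|z|^2)(1-|x|^2)}\right)^A,$$
where $\widetilde U$ is $U$ times a holomorphic function. It satisfies the same differential inequality as $U$.

Let $r\le1/2$, and consider the disc of centre $x$ and radius $r(1-|x|)$. There $Q\le Q(x)$. So $|\widetilde U|\le|\widetilde U(x)|$ on this disc, and $|\widetilde U|\le(1+r^2/8)^{-A}|\widetilde U(x)|$ on its boundary. The Cauchy--Pompeiu formula gives
$$1\le(1+r^2/8)^{-A}+Cr,$$
with $C$ independent of $r$ and $A$. This fails if we take $r$ small and then $A$ large, which proves the claim.

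The gradient estimate on $D(x,\delta/2)$ now gives $Q(x)\le CM\delta^{-A}$, and the lemma follows.
\end{proof}

\subsection{A local inequality at infinity.}

\begin{lemma}\label{lem-local}
For every $\e>0$ there is $C_\e$ with the following property. Let $|\eta|=1$ and $r\le1/8$. Let $u$ be a solution on $D(\eta,2r)$ such that $w=u/h$ is bounded. Then
$$\sup_{D(\eta,r)}|w|\le\e\sup_{D(\eta,2r)}|w|+C_\e\,r^{-1/2}\,\|\tr u\|_{L^2(\{|\xi-\eta|<2r\})}.$$
\end{lemma}

\begin{proof}
Otherwise there are $\eta_k,r_k,u_k$ such that $|w_k|\le1$ on $D(\eta_k,2r_k)$, $\sup_{D(\eta_k,r_k)}|w_k|\ge\e$, and $r_k^{-1/2}\|\tr u_k\|_{L^2}\to0$.

Choose $\gamma_k\in\Gamma$ such that $\gamma_k^{-1}((1-r_k)\eta_k)$ stays in a compact subset of $\D$. Along a subsequence, the M\"obius maps $\zeta\mapsto\gamma_k^{-1}(\eta_k(1+r_k\zeta))$ converge to a M\"obius map. The sets $\gamma_k^{-1}D(\eta_k,2r_k)$ converge to a domain $\Omega$ bounded by two circular arcs, one of which lies on $\partial\D$. By Lemma \ref{lem-holder} we may assume that $w_k\circ\gamma_k$ converges, locally uniformly up to the interior of this arc. The limit $w_\infty$ is not zero, and it vanishes on the arc.

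On these domains $h\circ\gamma_k=G(\cdot,\gamma_k^{-1}0)$. We may assume that the poles $\gamma_k^{-1}0$ converge, and the limit is not in $\overline\Omega$ because $r_k\le1/8$. After normalisation, $h\circ\gamma_k$ then converges to a positive solution $h_\infty$ on $\Omega$, which is a Green function or a Martin kernel. In both cases it has a trace on the arc. So $h_\infty w_\infty$ is a non zero solution with trace zero. This contradicts Proposition \ref{prop-uc}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-two}.}

Let $w=u/h$ and $\delta:=c_0\rho^2/\log(2+1/s)$, where $c_0$ is a small constant. In particular $100\delta\le\rho$. By \eqref{eq-rough},
\begin{equation}\label{eq-apriori}
|w(z)|\le C\delta^{-C}\qquad\text{whenever }\dist(z,I)\ge\delta/4.
\end{equation}
If $\dist(z,I)<\delta/4$ then $\omega(z,J')\le C\delta/\rho<1/4$, so such points do not concern us. If $s\ge1$, the proposition follows from \eqref{eq-apriori}. We assume from now on that $s<1$.

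Choose a function $\chi:\partial\D\to[0,1]$ which equals $1$ on $J'$, vanishes at distance at least $\rho/2$ from $J'$, and has $C^2$ norm at most $C\rho^{-2}$. Let $\varphi$ be the harmonic extension of $\chi\log s$. It is $\delta^{-1}$-Lipschitz if $c_0$ is small, and
$$s\le e^{\varphi(z)}\le s^{\,\omega(z,J')}.$$
Define
$$\Sigma:=\{z\in\D:1-|z|\le8\delta,\ \dist(z,I)\ge\delta/4\},\qquad M:=\sup_\Sigma|w|e^{-\varphi}.$$
This number is finite by \eqref{eq-apriori}, and Lemma \ref{lem-weight} applies with it. By that lemma, it is enough to prove that $M\le C\delta^{-C}$.

Let $z\in\Sigma$ and $\eta=z/|z|$. If $\dist(\eta,J')\ge\rho/2$, then $\varphi(z)\ge-8$, and \eqref{eq-apriori} gives $|w(z)|e^{-\varphi(z)}\le C\delta^{-C}$.

Otherwise $D(\eta,18\delta)$ is at distance at least $\delta$ from $I$, and its boundary meets the circle inside $J$. Each of its points either lies in $\Sigma$ or is covered by Lemma \ref{lem-weight}. As $\varphi$ varies by at most $36$ there, we get $|w|\le C_1Me^{\varphi(z)}$ on $D(\eta,18\delta)$, where $C_1$ depends only on $L$. We apply Lemma \ref{lem-local} with $r=9\delta$ and $\e=1/(2C_1)$:
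$$|w(z)|\le\frac M2e^{\varphi(z)}+C\delta^{-1/2}s\le\left(\frac M2+C\delta^{-1/2}\right)e^{\varphi(z)}.$$
The two cases together give $M\le M/2+C\delta^{-C}$, as desired. \qed

\section{Unique continuation at infinity}\label{sec-uc}

We now prove Proposition \ref{prop-uc}. A non zero solution with trace zero must change sign near every point of the arc. In the plane this forces nodal lines to run along the boundary, closer and closer to it. The main work is to exclude such lines. This is in the spirit of the theorems on Koebe arcs of holomorphic functions \cite{Mac}.

\subsection{Setting.}

Suppose that $u\ne0$. By interior unique continuation, $u$ vanishes on no open set. Choose upper half-plane coordinates $z=x+iy$ in which $u$ is defined on $[-3,3]\times(0,3]$ and has trace zero on $[-3,3]$. In this section we set
$$w:=u/K_\infty,\qquad\mathcal L:=K_\infty^{-1}LK_\infty.$$
The trace of $K_\infty$ is positive on $\R$. So $w$ is continuous on $[-3,3]\times[0,3]$ and vanishes on the base $[-3,3]$. We may assume that $|w|\le1$.

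The operator $\mathcal L$ is the hyperbolic Laplacian plus a bounded drift, and $\mathcal Lw=0$. In Euclidean terms, $|\Delta w|\le C|\nabla w|/y$. By Theorem \ref{th-ancona}(iv), the real axis can be ignored in the maximum principle for bounded $\mathcal L$-subsolutions on bounded sets.

Let $\mathcal N$ be the zero set of $w$ in $(-3,3)\times(0,3)$. We will use three facts.
\begin{enumerate}
\item[(a)] There is no non empty open subset of $(-2,2)\times(0,2)$ on whose boundary $w$ vanishes. This is the maximum principle.
\item[(b)] The set $\mathcal N$ accumulates at every point of $[-1,1]$. Otherwise $w$ would have a constant sign on a half-disc. Its infimum in absolute value is zero there, so it would vanish on an open set by Theorem \ref{th-ancona}(iii).
\item[(c)] Near each of its points, $\mathcal N$ consists of a positive even number of arcs issuing from this point \cite{HW,Bers}. So $\mathcal N$ is a locally finite graph without endpoints.
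\end{enumerate}

The next lemma says that the gradient of $w$ is rarely very small. Here and in Lemma \ref{lem-koebe} constants may depend on $w$.

\begin{lemma}\label{lem-jensen}
For $\delta$ small and any $T>0$, the set of $x\in[-1,1]$ with $|\partial w(x+i\delta)|\le e^{-T}$ has length at most $C\,T^{-1}\log^2(1/\delta)$.
\end{lemma}

\begin{proof}
On the rectangle $(-2,2)\times(\delta,2)$ the function $W=\partial w$ satisfies $|W|\le C/\delta$ and $\bar\partial W=\kappa W$, with $|\kappa|\le C/y$. Let $E$ be the Cauchy transform of $\kappa$ over this rectangle. It is continuous, and
$$|E(z)|\le C\int_\delta^2\frac{1+\log^+(1/|y-\operatorname{Im}z|)}y\,dy\le C\log^2(1/\delta).$$
The function $\Phi=We^{-E}$ is holomorphic, and $\log|\Phi|\le C\log^2(1/\delta)$. At a fixed point $z_0$ where $W\ne0$ we have $\log|\Phi(z_0)|\ge-C\log^2(1/\delta)$. The harmonic measure of the rectangle seen from $z_0$ is at least $c\,dx$ on $[-1,1]+i\delta$. The lemma follows from the subharmonicity of $\log|\Phi|$.
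\end{proof}

\subsection{Nodal arcs do not follow the boundary.}

Let $\mathcal C\subset\mathcal N$ be a compact simple arc contained in $[x_-,x_+]\times(0,1]$, where $[x_-,x_+]\subset[-1,1]$. Assume that it joins the two vertical sides of this rectangle. For $x\in[x_-,x_+]$, let $x+ir(x)$ be the lowest point of $\mathcal C$ above $x$. Set
$$\tau_x:=\{x+iy:0<y\le r(x)\},\qquad M(x):=\sup_{\tau_x}|w|.$$
For $x_1<x_2$, let $R(x_1,x_2)$ be the Jordan domain bounded by $[x_1,x_2]$, $\tau_{x_1}$, $\tau_{x_2}$ and a subarc of $\mathcal C$. Its closure contains $\tau_x$ for $x_1<x<x_2$. By the maximum principle,
\begin{equation}\label{eq-under}
|w|\le\max(M(x_1),M(x_2))\qquad\text{on }R(x_1,x_2).
\end{equation}
We first show that each narrow passage under $\mathcal C$ costs a definite factor.

\begin{lemma}\label{lem-pinch}
There are $\Lambda\ge4$ and $\theta<1$, depending only on $L$, such that
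$$M(x)\le\theta\max(M(x_1),M(x_2))\qquad\text{whenever }x_1<x-\Lambda r(x)\text{ and }x+\Lambda r(x)<x_2.$$
\end{lemma}

\begin{proof}
Let $v$ be $|w|/\max(M(x_1),M(x_2))$ on $R(x_1,x_2)$, and zero elsewhere. Write $r=r(x)$ and $p=x+ir$. On the half-disc $\mathcal D$ of centre $x$ and radius $\Lambda r$, the function $v$ is a continuous $\mathcal L$-subsolution. It takes values in $[0,1]$ and vanishes on $\mathcal C$.

Let $B_t$ be the closed hyperbolic ball of centre $p$ and radius $t$. The arc $\mathcal C$ contains $p$ and leaves $B_2$, and $B_2\subset\mathcal D$ if $\Lambda$ is large. Start the diffusion generated by $\mathcal L$ anywhere in $B_1$. Its drift is bounded, so with probability at least $c_1>0$ it draws a loop around $p$ before leaving $B_2$. It then meets $\mathcal C$. Hence
$$1-v\ge c_1\qquad\text{on }B_1.$$

To push this bound down the segment $\tau_x$, we use
$$q(z):=\frac{K_\infty(p)\,G(z,p)}{K_\infty(z)},$$
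which is bounded and satisfies $\mathcal Lq=0$ on $\mathcal D\setminus B_1$. By Theorem \ref{th-ancona}(i), $q\le C_2$ on $\partial B_1$. By (ii), $q\ge c_2>0$ on $\tau_x\setminus B_1$. These constants do not depend on $\Lambda$.

Let $z$ lie on the semicircle bounding $\mathcal D$, and let $p'=x+i\Lambda r$. This point is at bounded distance from the geodesics $[z,p]$, $[z,\infty)$ and $[p,\infty)$. So (ii) gives
$$q(z)\asymp G(p,p')\,G(p',p)\le C\Lambda^{-c}.$$
Fix $\Lambda$ so large that $q\le c_2/2$ on the semicircle. The maximum principle on $\mathcal D\setminus B_1$ gives $1-v\ge(c_1/C_2)(q-c_2/2)$. So $1-v$ is bounded below on $\tau_x$ by a positive constant.
\end{proof}

\begin{lemma}\label{lem-koebe}
For every $l>0$ there is $\e>0$ such that no arc of $\mathcal N$ contained in $[-1,1]\times(0,\e]$ has a horizontal projection of length at least $l$.
\end{lemma}

\begin{proof}
Suppose that there is such an arc, with $\e$ very small. Passing to a subarc, we are in the above situation with $x_+-x_-=l$. Set
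$$l_j:=2^{-j}l/8,\qquad\e_j:=2\cdot8^{-j}\e.$$
Let $I_0=[x_-,x_+]$, and let $I_{j+1}$ be $I_j$ with a piece of length $l_j$ removed at each end. All these intervals have length at least $l/2$. We prove by induction that
$$E_j:=\{x\in I_j:\dist(x,\mathcal C)\ge\e_j\}\qquad\text{has length at most }l_j/2.$$
This is a contradiction, because $\mathcal C$ is compact in the open half-plane and so $E_j=I_j$ for large $j$.

The set $E_0$ is empty. Assume the claim for $j$. In each of the two pieces removed from $I_j$, the points with $\dist(x,\mathcal C)<\e_j$ have total length at least $l_j/2$. Each of them is within $\e_j$ of a point where $r<\e_j$. The ratio $l_j/\e_j=4^jl/(16\e)$ is large. So each piece contains at least $c\,l_j/\e_j$ points where $r<\e_j$, at distance more than $\Lambda\e_j$ from one another and from the ends of the piece.

Apply Lemma \ref{lem-pinch} to these points in pairs, one on each side, going inwards. If $x_1,x_2$ is the innermost pair, \eqref{eq-under} gives
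$$|w|\le\exp(-c\,l_j/\e_j)\qquad\text{on }R(x_1,x_2).$$
For $x\in E_{j+1}$, the half-disc of centre $x$ and radius $\e_{j+1}$ misses $\mathcal C$, $\tau_{x_1}$ and $\tau_{x_2}$. It therefore lies in $R(x_1,x_2)$. With $\delta=\e_{j+1}/2$, the gradient estimate gives
$$|\partial w(x+i\delta)|\le C\delta^{-1}\exp(-c\,l_j/\e_j)\le\exp\big(-c\,l_j/(2\e_j)\big).$$
By Lemma \ref{lem-jensen},
$$\frac{|E_{j+1}|}{l_{j+1}}\le C\,\frac{\e_j}{l_j^2}\log^2\frac1\delta\le C\,l^{-2}\,2^{-j}\,\e\log^2\frac{8^{j+1}}\e.$$
If $\e$ is small, this is at most $1/2$ for all $j$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-uc}.}

For $[\eta-t,\eta+t]\subset[-1,1]$, consider the box $Q(\eta,t):=(\eta-t,\eta+t)\times(0,t)$. We first prove the following.

\smallskip
\noindent\emph{Some neighbourhood of $\eta$ meets only finitely many components of $\mathcal N\cap Q(\eta,t)$. In particular, by (b), one of them accumulates at $\eta$.}
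\smallskip

Let $\e<t$ be given by Lemma \ref{lem-koebe} for $l=t/4$. Let $Q':=[\eta-3t/4,\eta+3t/4]\times(0,\e]$, and let $z\in\mathcal N\cap Q'$ satisfy $|\re z-\eta|<t/2$. By (c) we can follow $\mathcal N$ from $z$ in both directions without ever stopping. By (a), this path makes no loop in $Q'$. If it stayed in $Q'$, it would be a properly embedded line in the upper half-plane. One of the two sides of this line would lie in $Q'$, contradicting (a). So the path leaves $Q'$, and by the choice of $\e$ it reaches the top side first. This side is a compact subset of $Q(\eta,t)$. By (c), it meets finitely many components of $\mathcal N\cap Q(\eta,t)$. This proves the statement.

Apply it to $Q:=Q(0,1)$. In the resulting neighbourhood of $0$, choose infinitely many boxes $Q(\eta_j,t_j)\subset Q$ with disjoint closures. Each of them contains a connected subset $N_j$ of $\mathcal N$ which accumulates at $\eta_j$. Two of these sets, say $N_1$ and $N_2$, lie in the same component of $\mathcal N\cap Q$. Adding to them a compact path of this component, we get a connected set $N\subset\mathcal N\cap Q$. It accumulates at $\eta_1$ and at $\eta_2$, and it misses a small half-disc situated between the two boxes.

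Pick $z$ in this half-disc with $w(z)\neq0$. By (a), the component of $\{w\ne0\}$ containing $z$ is not contained in $Q$. So $z$ is joined to a point of $\partial Q$ of positive height by a path on which $w\ne0$. Add to this path the vertical segment from $z$ down to the real axis. The union contains a crosscut of $Q$ which separates $\eta_1$ from $\eta_2$ and does not meet $N$. This contradicts the connectedness of $N$. \qed

\section{Hitting measures and fixed energy}\label{sec-hitting}

\subsection{Proof of Theorem \ref{th-diffusion}.}\label{subsec-hitting}

We first check that $L=\Delta_g+Y$ is weakly coercive. Let $\pi$ be the lift of its smooth invariant measure on $S$. For $f\in C_c^\infty(\widetilde S)$,
$$-\int fLf\,d\pi=\int|\nabla f|^2\,d\pi\ge c\int f^2\,d\pi,$$
by comparison with the hyperbolic plane. So the principal Dirichlet eigenvalue of $-L$ on any smooth bounded domain is at least $c$. By exhaustion, $L+c/2$ has a positive solution on $\widetilde S$.

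By Martin's theory the diffusion converges to the circle, and its hitting measure from $x$ is $d\nu_x(\xi)=K_\xi(x)\,d\nu(\xi)$, where $\nu=\nu_0$. Hence $\nu(\gamma E)=\int_Ec(\gamma,\xi)\,d\nu(\xi)$. The measure $\nu$ has full support, because $\Gamma$ acts minimally on the circle. It is also ergodic. Indeed, if $E$ is invariant then $x\mapsto\nu_x(E)$ is a solution on $S$, hence a constant, and this constant is $0$ or $1$ by martingale convergence.

The following lemma is of a standard type, compare \cite{BHM}. We give a proof which also covers the situation of the appendix.

\begin{lemma}\label{lem-class}
If $\nu^1$ and $\nu^2$ are not singular, then $\ell_{L_1}=\ell_{L_2}$.
\end{lemma}

\begin{proof}
By ergodicity the two measures are equivalent. The density $f=d\nu^2/d\nu^1$ satisfies
\begin{equation}\label{eq-density}
f(\gamma\xi)\,c_1(\gamma,\xi)=f(\xi)\,c_2(\gamma,\xi)\qquad\text{almost everywhere.}
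\end{equation}
It is enough to show that $f$ has a positive continuous version. Indeed \eqref{eq-density} then holds at $\xi=\gamma^+$, and we conclude by \eqref{eq-periods}.

By the differentiation theorem on the circle, there is $\xi_0$ with $f(\xi_0)>0$ such that the $\nu^1$-average of $|f-f(\xi_0)|$ over arcs containing $\xi_0$ tends to zero with their length. Choose $\gamma_n\in\Gamma$ such that $\gamma_n0\to\xi_0$ at bounded distance from a geodesic ray. We may assume that $\gamma_n^{-1}0\to\eta$ and $\gamma_n^{-1}\xi_0\to\xi_1\neq\eta$. Let $I$ be a closed arc around $\xi_1$ which misses $\eta$. The arcs $\gamma_nI$ contain $\xi_0$ for large $n$ and shrink to it. Moreover,
$$c_i(\gamma_n,\xi)/h_i(\gamma_n^{-1}0)\longrightarrow\Theta_i(\eta,\xi)\qquad\text{uniformly for }\xi\in I.$$
In particular $\gamma_n$ has bounded distortion on $I$ for $\nu^1$, so $f\circ\gamma_n\to f(\xi_0)$ in $L^1(I,\nu^1)$. By \eqref{eq-density}, $f$ coincides almost everywhere on $I$ with a positive multiple of $\Theta_1(\eta,\cdot)/\Theta_2(\eta,\cdot)$. The translates of the interior of $I$ cover the circle, so \eqref{eq-density} gives a positive continuous version everywhere.
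\end{proof}

Suppose now that the two hitting measures are not singular. Lemma \ref{lem-class} and Theorem \ref{th-main} give $(\phi^*L_2)u=\alpha\beta^{-1}L_1(\beta u)$. Taking $u=1$, we find $L_1\beta=0$ on $S$. So $\beta$ is constant, and $\phi^*L_2=\alpha L_1$. \qed

\subsection{Proof of Corollary \ref{cor-energy}.}

The assumption on $\lambda$ makes both operators weakly coercive. By Theorem \ref{th-main},
$$(\Delta_{\phi^*g_2}+\lambda)u=\alpha\,\beta^{-1}(\Delta_{g_1}+\lambda)(\beta u).$$
The principal symbols give $\phi^*g_2=\alpha^{-1}g_1$, so $\Delta_{\phi^*g_2}=\alpha\Delta_{g_1}$. The first order terms then show that $\beta$ is constant. What remains is $\lambda=\alpha\lambda$, and so $\alpha=1$. \qed

\appendix

\section{Diffusions and finitely supported random walks.}

We prove Theorem \ref{th-walk}. Kosenko and Tiozzo \cite{KT} observed that the Na\"im kernel of a finitely supported walk is not injective across the axis of an element of $\Gamma$. They compared this with the Liouville kernel, whose injectivity they read on its Fourier transform. We replace that computation by Proposition \ref{prop-uc}.

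Let $G^\mu$ be the Green function of the walk, with the identity $e$ as origin. We use the following known facts \cite{Anc88,INO,CT}. The function $G^\mu$ decays exponentially, and is multiplicative along geodesics as in Theorem \ref{th-ancona}(ii). The Martin boundary is $\partial\Gamma$, and the Martin kernels $K^\mu_\xi$ are H\"older in $\xi$. The limit defining the Na\"im kernel $\Theta_\mu$ exists, and is positive and continuous.

The proofs of Lemmas \ref{lem-class} and \ref{lem-naim} use nothing more. So if the hitting measure of $\mu$ is not singular to that of a diffusion $L$, there are positive continuous functions $a,b$ with
\begin{equation}\label{eq-walk}
\Theta_\mu(\eta,\xi)=b(\eta)\,\Theta_L(\eta,\xi)\,a(\xi).
\end{equation}

Fix $\gamma\ne e$. Its fixed points cut the circle into two open arcs $I$ and $J$.

\begin{lemma}\label{lem-kernel}
There is a non zero finite signed measure $\sigma$ on $I$ such that $\int\Theta_\mu(\eta,\xi)\,d\sigma(\xi)=0$ for all $\eta\in J$.
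\end{lemma}

\begin{proof}[Proof of (Lemma \ref{lem-kernel} $\Rightarrow$ Theorem \ref{th-walk})]
By \eqref{eq-walk}, the solution $\int a(\xi)K^L_\xi\,d\sigma(\xi)$ has trace zero on $J$. It vanishes by Proposition \ref{prop-uc}. Theorem \ref{th-ancona}(v) gives $\sigma=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-kernel}]
Let $B$ be the set of $x\in\Gamma$ such that $x\cdot0$ is within distance $R$ of the axis of $\gamma$. Take $R$ so large that $e\in B$ and that the walk cannot jump over $B$. The set $B$ is a union of finitely many orbits $\langle\gamma\rangle x_1,\dots,\langle\gamma\rangle x_N$. Let $\Omega$ be the part of $\Gamma\setminus B$ on the side of $J$.

Let $\xi\in I$. Multiplicativity gives $G^\mu(x,z)/G^\mu(e,z)\le C_\xi\,G^\mu(x,e)$ for $x\in B\cup\Omega$ and $z$ close to $\xi$. So $K^\mu_\xi$ is bounded on $B\cup\Omega$ and summable on $B$. Let $\Pi(x,\cdot)$ be the distribution of the first visit to $B$ of the walk started at $x$. The Markov property and dominated convergence give
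\begin{equation}\label{eq-entrance}
K^\mu_\xi(x)=\sum_{x'\in B}\Pi(x,x')\,K^\mu_\xi(x')\qquad\text{for }x\in\Omega.
\end{equation}

Choose $\xi_0,\dots,\xi_N\in I$ in distinct $\langle\gamma\rangle$-orbits. The sequences $M_{ij}(n):=K^\mu_{\xi_j}(\gamma^nx_i)$ form an $N\times(N+1)$ matrix over the commutative convolution ring $\ell^1(\Z)$. There are more unknowns than equations, so Cramer's rule, applied to a maximal non zero minor, gives a non zero vector $(t_j)\in\ell^1(\Z)^{N+1}$ in its kernel. This means that
$$u:=\sum_{j,n}t_j(n)\,K^\mu_{\xi_j}\circ\gamma^{-n}$$
vanishes on $B$. The series converges uniformly on $B\cup\Omega$. By \eqref{eq-equiv} its terms are multiples of Martin kernels with poles in $I$, so \eqref{eq-entrance} shows that $u=0$ on $\Omega$. More precisely, $u=\int K^\mu_\xi\,d\sigma(\xi)$ with
$$\sigma:=\sum_{j,n}t_j(n)\,K^\mu_{\xi_j}(\gamma^{-n})\,\delta_{\gamma^n\xi_j},$$
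and this measure is finite and non zero. To conclude, divide $u(x)=0$ by $G^\mu(x,e)$ and let $x\in\Omega$ tend to $\eta\in J$.
\end{proof}

\end{document}
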